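\documentclass[12pt,a4paper]{article}
\usepackage{amssymb,amsmath,amsthm,hyperref}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\ga}{\mathbb{G}_{\mathrm a}}
\newcommand{\gm}{\mathbb{G}_{\mathrm m}}
\newcommand{\h}{\mathfrak{h}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\tors}{\mathrm{tors}}
\newcommand{\alg}{\mathrm{alg}}
\DeclareMathOperator{\td}{td}
\DeclareMathOperator{\cl}{cl}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\Diag}{Diag}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}
\newcommand{\Step}[1]{\par\medskip\noindent{\slshape\bfseries Step #1}\par\noindent}

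\newtheorem{prop}{Proposition}[section]
\newtheorem{cor}[prop]{Corollary}
\newtheorem{theorem}[prop]{Theorem}
\newtheorem{lemma}[prop]{Lemma}
\newtheorem*{thm}{Theorem}
\theoremstyle{definition}
\newtheorem{defn}[prop]{Definition}

\title{The exponential maps of commutative algebraic groups, modulo torsion}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $G$ be a complex semiabelian variety, split or not, or more generally a commutative algebraic group with no vector quotient. It is shown that every rotund subvariety of the tangent bundle of $G$ has a Zariski-dense set of points which lie on the graph of the exponential map up to torsion. This is a case of a theorem on the intersections of algebraic varieties with arbitrary analytic subgroups, which is deduced from a vanishing theorem for constructible sheaves. As a consequence, the complex field expanded by the exponential maps of all commutative algebraic groups, each taken modulo torsion, is quasiminimal.
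\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Exponential points}

Let $S$ be a semiabelian variety, with Lie algebra $LS$ and tangent bundle $TS=LS\times S$. An irreducible subvariety $V$ of $TS$ is \emph{rotund} if its image in $T(S/H)$ has dimension at least $\dim S/H$, for every connected algebraic subgroup $H$. Kirby showed that this count of dimensions suffices to solve the differential equation satisfied by the exponential map.

\begin{theorem}[Kirby, \cite{Kir09}]\label{kirby}
Let $F$ be a differentially closed field of characteristic zero, and let $S$ be defined over its constants. Then every rotund subvariety of $TS$ contains a solution of the exponential differential equation of $S$.
\end{theorem}

The analytic problem behind this theorem is to find a point $(x,\exp_S x)$ on a complex rotund variety $V$. Zilber's exponential-algebraic closedness conjecture \cite{Zil05,BK18} predicts such a point, under a further freeness condition on $V$. Bays and Kirby \cite{BK18} proved that the case of tori implies Zilber's conjecture that $\langle\C;+,\cdot,\exp\rangle$ is \emph{quasiminimal}, meaning that each definable subset of $\C$ is countable or has countable complement. Exponential points have been found when $V$ dominates $LS$ and $S$ is split \cite{BM17,AKM23}, when $S$ is a torus and $V$ projects to a curve in $LS$ \cite{MM24}, and when $V$ is the product of a linear space with a subvariety of a torus or an abelian variety \cite{Gal23,Gal24}. The complex power functions give a quasiminimal structure \cite{GK24}, whereas some entire functions do not \cite{Dem26}.

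One can also keep $V$ arbitrary, and allow the error $y-\exp_S x$ to range over a countable subgroup of $S$. For tori, Kirby \cite{Kir19} did this with any subgroup which is dense in the complex topology. His argument is local: the error takes an open set of values, and an open set meets a dense subgroup.

In this paper the error is only allowed to be a torsion point. The closure of the torsion is the maximal compact subgroup, so there is now a global problem, which is to show that the error ever lies in that subgroup. For $\gm^n$ this means solving the equations $|y_j|=e^{\re x_j}$ on $V$. For a non-split extension of an elliptic curve by $\gm$ or by $\ga$, the equations involve the Weierstrass functions $\sigma$ or $\zeta$. We solve them for all commutative groups by a single topological argument.

\subsection{Commutative algebraic groups}\label{groups}

Throughout, a \emph{group} is a connected commutative algebraic group over an algebraically closed field of characteristic zero, written additively. Subvarieties are locally closed. A group $G$ is an extension of an abelian variety by the product of a torus and a vector group $U_G$, and $G/U_G$ is semiabelian. We identify a vector group with its Lie algebra, and write $\Diag_G=\{(u,u)\mid u\in U_G\}$, an algebraic subgroup of $TG=LG\times G$.

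Since groups are divisible, a surjective homomorphism of groups is surjective on torsion points, and each component of its kernel contains a torsion point. It is also surjective on the subgroups $U_G$. Let $G^t$ be the Zariski closure of $G_\tors$. It is connected, $G/G^t$ is a vector group, and $G$ is the product of $G^t$ and a vector subgroup. We say that $G$ has \emph{dense torsion} if $G=G^t$, that is, if $G$ has no nonzero vector quotient. Semiabelian varieties have dense torsion, and so do universal vector extensions of abelian varieties. A subgroup with dense torsion is defined over any algebraically closed field of definition of $G$.

Over $\C$, let $\Lambda_G=\ker\exp_G$. The maximal compact subgroup $K_G=\exp_G(\R\Lambda_G)$ is the closure of $G_\tors$ in the complex topology. A subgroup $H$ with dense torsion is determined by the sublattice $\Lambda_G\cap LH$, so $G$ has only countably many such subgroups.

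We identify $LG^*$ with the space of invariant $1$-forms on $G$. These forms are closed. If one of them vanishes on an irreducible subvariety $Z$, then it vanishes on the group generated by $Z-Z$, because that group is the image of some $Z^{2l}$ under an alternating sum.

\begin{defn}
An irreducible subvariety $V$ of $TG$ is \emph{rotund} if, for each subgroup $H$ of $G$ with dense torsion, the image of $V$ in $T(G/H)/\Diag_{G/H}$ has dimension at least $\dim G/H$.
\end{defn}

For semiabelian varieties this is the definition given above. For a complex group $G$ we put
\[\Gamma_G=\{(x,y)\in TG \mid y-\exp_G x\in G_\tors\}.\]

\subsection{Outline of the paper}

A form $\eta\in LG^*$ has \emph{imaginary periods} if $\eta(\Lambda_G)\subseteq i\R$. It then defines a continuous homomorphism $h_\eta:G\to\R$ by $h_\eta(\exp_G x)=\re\eta(x)$. In section~\ref{half} we bound the cohomology of the part of a subvariety which lies in a half-space $h_\eta\ge a$, and we control the set of $\eta$ for which the bound gets worse. Section~\ref{ec} integrates this information over $\eta$ to give the following.

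\begin{thm}[\ref{analytic}, Intersections with analytic subgroups]
Let $G$ be a complex group and $\h$ a complex subspace of $LG$, such that no nonzero algebraic homomorphism $G\to\ga$ kills $\exp_G\h$. Let $V$ be an irreducible subvariety of $G$ with $T_vV+\h=LG$ at some smooth point $v$. Then for every $g\in G$, the set $V\cap(g+\exp_G\h+G_\tors)$ is Zariski-dense in $V$.
\end{thm}

Taking the analytic subgroup to be the graph of an exponential map, we get an analytic form of theorem~\ref{kirby}. No freeness is assumed.

\begin{thm}[\ref{EC}, Existential closedness modulo torsion]
Let $G$ be a complex group with dense torsion, and let $V$ be a rotund subvariety of $TG$. Then $V\cap\Gamma_G$ is Zariski-dense in $V$. For every sufficiently large integer $m$, the image of $V$ under multiplication by $m$ meets the graph of $\exp_G$ itself.
\end{thm}

Section~\ref{qm} draws the model-theoretic conclusion.

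\begin{thm}[\ref{QM}, Quasiminimality]
The expansion of the complex field by the relations $\Gamma_G$, for all complex groups $G$ at once, is quasiminimal.
\end{thm}

We have not been able to remove the torsion from these statements. In particular, the paper does not settle either of Zilber's conjectures for the exact exponential map.

Several of the tools have a history. Morse theory for the primitive of a closed $1$-form is the basis of Simpson's Lefschetz theorem \cite{Sim93}; see \cite{Rog24} for open varieties. Proposition~\ref{support} is modelled on the generic vanishing theorems for perverse sheaves on commutative groups \cite{GL96,LMW,FFK}. Lemma~\ref{radon} is Brylinski's argument for the Radon transform \cite{Bry86}, and the passage from half-spaces to rays is the computation which inverts the Fourier--Sato transform \cite[\S3.7]{KS}. The differential algebra is that of Ax \cite{Ax71} and Kirby \cite{Kir09}, which Bertrand \cite{Ber08} extended to groups with no vector quotient. Section~\ref{qm} adapts the strategy of \cite{BK18}, using a pregeometry defined by derivations as in \cite{Kir10}.

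\section{Cohomology of half-spaces}\label{half}

\subsection{Constructible complexes}

In this section varieties are complex and carry the complex topology, and sheaves are sheaves of $\Q$-vector spaces. For a variety $Y$, let $D^{\le m}(Y)$ be the class of bounded, algebraically constructible complexes $\cA$ such that
\[\dim\supp\mathcal H^i(\cA)\le m-i\quad\text{for every } i,\]
where a negative bound means that the support is empty. This class is preserved by extension by zero, and pullback along a smooth map of relative dimension $u$ takes $D^{\le m}$ into $D^{\le m+u}$. We use two standard facts, for which see \cite[\S4]{BBD}, \cite[chapters VIII and X]{KS} or \cite{MS}.
\begin{itemize}
\item[(A)] (Artin vanishing.) If $q$ is an affine morphism then $Rq_*$ preserves $D^{\le m}$.
\item[(V)] (Vanishing cycles.) Let $\cA\in D^{\le m}(Y)$, and let $f$ be holomorphic near $y$ with $f(y)=0$. Then $(R\Gamma_{\{\re f\ge0\}}\cA)_y$ has no cohomology in degrees greater than $m$. Given a Whitney stratification adapted to $\cA$, this stalk is zero unless $df$ vanishes at $y$ on the stratum through $y$.
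\end{itemize}
We also use repeatedly that a closed half-space in $\R^d$ has no compactly supported cohomology in any degree.

\subsection{Forms which kill no subgroup}

For $\eta\in LG^*$, let $N(\eta)$ be the largest connected algebraic subgroup of $G$ on which $\eta$ vanishes.

\begin{lemma}\label{morse}
Suppose $\eta$ has imaginary periods and $N(\eta)=0$. Then for every $\cA\in D^{\le m}(G)$ and $a\in\R$,
\[H^i_c(\{h_\eta\ge a\},\cA)=0\quad\text{for } i>m.\]
\end{lemma}

\begin{proof}
Write $h=h_\eta$. By truncating and stratifying, $\cA$ is an iterated extension of complexes $\cL[-l]$, extended by zero, where $\cL$ is a local system on a smooth irreducible subvariety $Y$ with $\dim Y+l\le m$. So it is enough to show that
\[H^i_c(Y\cap\{h\ge a\},\cL)=0\quad\text{for } i>\dim Y.\]

\Step{1: A compactification}
Since $N(\eta)=0$, we have $\dim U_G\le1$. The group $G$ is a Zariski-locally trivial principal bundle over an abelian variety, with fibre $U_G\times\gm^e$. Complete each factor of the fibre to $\PP^1$, obtaining a complete variety $\bar G$. In a local trivialization with fibre coordinates $u,t_1,\dots,t_e$,
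\[\eta=c\,du+\sum_j\mu_j\frac{dt_j}{t_j}+\eta_0,\]
where $\eta_0$ is a regular form on the base and the first term is absent if $U_G=0$. Again because $N(\eta)=0$, the constant $c$ is nonzero and the $\mu_j$ are linearly independent over $\Q$.

Let $\bar Y$ be the closure of $Y$ in $\bar G$. Embed $Y$ in $\bar Y\times\R$ as the graph of $h$, and let $\cG$ be the extension of $\cL$ by zero. The projection $s:\bar Y\times\R\to\R$ is proper. Putting $\cF=Rs_*\cG$, we have to bound the cohomology $H^i_c([a,\infty),\cF)$. For $t\in\R$, let $M_t^-$ and $M_t^+$ be the restrictions of $R\Gamma_{\{s\le t\}}\cG$ and $R\Gamma_{\{s\ge t\}}\cG$ to $\bar Y\times\{t\}$. By proper base change,
\begin{equation}\label{micro}
(R\Gamma_{(-\infty,t]}\cF)_t=R\Gamma(\bar Y,M_t^-),\qquad
(R\Gamma_{[t,\infty)}\cF)_t=R\Gamma(\bar Y,M_t^+).
\end{equation}

\Step{2: Points at infinity}
We show that $M_t^\pm$ vanish on $\bar Y\smallsetminus G$. Take a resolution $\tilde Y\to\bar Y$ which is an isomorphism over $Y$, such that $\tilde Y\smallsetminus Y$ is a divisor with normal crossings. By proper base change, it suffices to prove the same statement on $\tilde Y$, at a point $z$ lying over $\bar Y\smallsetminus G$.

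Choose local coordinates centred at $z$ in which the divisor is $z_1\cdots z_l=0$. Each $t_j$ is a unit times a Laurent monomial in $z_1,\dots,z_l$. We claim that near $z$ there is a holomorphic vector field $\theta$, tangent to each component of the divisor, with $\eta(\theta)=1$.

If $u(z)=\infty$, then $1/u$ is a unit times a nonconstant monomial $w$ in $z_1,\dots,z_l$. We may suppose that $z_1$ divides $w$. Then $w\,\eta(z_1\partial/\partial z_1)$ is a unit, and we take $\theta$ to be $wz_1\partial/\partial z_1$ divided by this unit. Otherwise $u$ is holomorphic at $z$ or absent, and some $t_j(z)$ is $0$ or $\infty$. We may suppose that the orders $n_j$ of the $t_j$ along $z_1=0$ are not all zero. Then $\eta(z_1\partial/\partial z_1)$ is holomorphic, with value $\sum n_j\mu_j\ne0$ at $z$, and we divide $z_1\partial/\partial z_1$ by it. This proves the claim.

The real flow of $\theta$ preserves $Y$ and increases $h$ at unit speed. Hence the flow of $(\theta,\partial/\partial s)$ on $\tilde Y\times\R$ preserves the graph of $h$. It identifies a neighbourhood of $(z,t)$ with a product, having $s$ as its second coordinate, on which our sheaf is pulled back from the first factor. Both local cohomology complexes therefore vanish at $(z,t)$.

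\Step{3: Finite points}
Fix an algebraic Whitney stratification of $\bar Y\cap G$ in which $Y$ is a union of strata. On each stratum, the zeros of the restriction of $\eta$ form an algebraic subset. This subset contains no curve $Z$, since $\eta$ would vanish on the group generated by $Z-Z$. So there are only finitely many such zeros in all.

Near a point $y$ with $h(y)=t$, the function $h-t$ is the real part of a holomorphic primitive of $\eta$. By (V), the stalks of $M_t^\pm$ at $y$ vanish unless $y$ is one of these zeros, and they have no cohomology above degree $\dim Y$. Together with step~2, this shows that the complexes \eqref{micro} have no cohomology above degree $\dim Y$, and that they are zero for $t$ outside a finite set. Outside that set the microsupport of $\cF$ lies in the zero section, so $\cF$ is locally constant there \cite[5.4.5]{KS}.

Cut $[a,\infty)$ into finitely many intervals $[t,t')$, with $t'\le\infty$, on whose interiors $\cF$ is locally constant. For each of them, $R\Gamma_c([t,t'),\cF)$ is the fibre of the map $\cF_t\to R\Gamma((t,t'),\cF)$, which is the first complex in \eqref{micro}. The lemma follows from the long exact sequences of compactly supported cohomology.
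\end{proof}

\subsection{Quotients by hyperplanes}

The group $N(\eta)$ can move continuously with $\eta$, because $\eta$ kills a hyperplane of $U_G$. The next lemma deals with this. Suppose $u=\dim U_G\ge1$, and let $P\cong\PP^{u-1}$ be the space of linear hyperplanes of $U_G$. For $J\in P$, let $q_J:G\to G/J$ be the quotient map.

\begin{lemma}\label{radon}
Let $\cA\in D^{\le m}(G)$ and let $c\ge0$ be an integer. There is a Zariski-closed set $P_c\subseteq P$, of dimension at most $u-2-c$, such that for each $J\notin P_c$ there is a distinguished triangle
\[\cB_J\longrightarrow Rq_{J!}\cA\longrightarrow\cC_J\longrightarrow\]
in which $\cB_J\in D^{\le m+c}(G/J)$ and $\cC_J$ is pulled back from $G/U_G$.
\end{lemma}

\begin{proof}
Put $S=G/U_G$. Let $E\to S$ be the projective completion of the affine bundle $G\to S$, and $E^\vee\to S$ the dual projective bundle. Extend $\cA$ by zero to $E$ and pull it back to a complex $\cA'\in D^{\le m+u}(E\times_SE^\vee)$. Let $\iota:I\to E\times_SE^\vee$ be the incidence divisor, $O$ its complement, and $q$ the projection to $E^\vee$. Put $\cR=R(q\iota)_*\iota^*\cA'$.

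Both $I$ and $E\times_SE^\vee$ are smooth over $E$, so $\iota^!\cA'=\iota^*\cA'[-2]$. The localization triangle therefore gives a triangle
\[\cB\longrightarrow\cR\longrightarrow\cC\longrightarrow,\qquad
\cB=R(q|_O)_*(\cA'|_O)[1],\quad \cC=Rq_*\cA'[2].\]
By proper base change, $\cC$ is pulled back from $S$. The morphism $q|_O$ is affine, so $\cB\in D^{\le m+u-1}(E^\vee)$ by (A).

Remove from $E^\vee$ the section given by the hyperplanes at infinity. What is left maps to $P$, and its fibre over $J$ is $G/J$. By base change, $\cR$ restricts on this fibre to $Rq_{J!}\cA$. The support of $\mathcal H^i(\cB)$ has dimension at most $m+u-1-i$. By the fibre dimension theorem, it meets $G/J$ in dimension at most $m+c-i$ for all $J$ outside a closed set of dimension at most $u-2-c$. Let $P_c$ be the union of these finitely many sets.
\end{proof}

\subsection{The exceptional forms}\label{setting}

Let $X$ be a smooth irreducible subvariety of $G$, of dimension $n$. Let $\eta_1,\dots,\eta_r$ be invariant forms with imaginary periods, whose restrictions to $T_xX$ are $\C$-linearly independent for every $x\in X$. Write $R$ for their real span. For $j\ge0$, let $\Sigma_j$ be the set of nonzero $\eta\in R$ such that
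\[H^{2n-j}_c(X\cap\{h_\eta\ge a\},\Q)\ne0\quad\text{for some } a\in\R.\]

\begin{prop}\label{support}
The set $\Sigma_j$ is contained in a countable union of real algebraic cones in $R$, each of dimension at most $j$.
\end{prop}

\begin{proof}
There are only countably many possibilities for $H=N(\eta)^t$, so we may fix $H$ and consider only the corresponding $\eta$. Put $G_1=G/H$. The subgroup $N(\eta)/H$ is a vector group, so it is the kernel of $\eta$ on $U_{G_1}$. We treat separately the forms which vanish on $U_{G_1}$ and those which do not.

Let $R'$ be the space of forms in $R$ which vanish on $H$, and in the first case also on $U_{G_1}$. Let $r'=\dim_\R R'$. If $r'\le j$ then $R'$ itself is a suitable cone, so suppose $r'>j$. The complex span $R'_\C$ has dimension $r'$ over $\C$. Let $G_2$ be the quotient of $G_1$ by the common kernel of $R'$ on $U_{G_1}$. The forms in $R'$ descend to $G_2$, and the restriction map $R'_\C\to U_{G_2}^*$ is surjective.

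The map $q:X\to G_2$ has rank at least $r'$ everywhere, so its fibres have dimension at most $n-r'$. The fibres of dimension $f$ lie over a set of dimension at most $n-f$, and they have no compactly supported cohomology above degree $2f$. As $(n-f)+2f\le 2n-r'$, we get
\[\cA:=Rq_!\Q_X\in D^{\le 2n-r'}(G_2).\]

In the first case $G_2=G/N(\eta)$. Since $2n-j>2n-r'$, lemma~\ref{morse} shows that $\eta\notin\Sigma_j$.

In the second case $G/N(\eta)=G_2/J$, where the hyperplane $J$ is the kernel of $\eta$ on $U_{G_2}$. Apply lemma~\ref{radon} with $c=r'-j-1$, and suppose $J\notin P_c$. Then $\cB_J\in D^{\le 2n-j-1}$, so by lemma~\ref{morse} it has no compactly supported cohomology of degree $2n-j$ on $\{h_\eta\ge a\}$. The fibres of this half-space over $G_2/U_{G_2}$ are closed half-planes, so $\cC_J$ has no compactly supported cohomology on it at all. Thus $\eta\notin\Sigma_j$.

The remaining forms have $J\in P_c$. If there are any, they lie in the preimage in $R'_\C$ of the affine cone over $P_c$. This is a complex algebraic cone of dimension at most $r'-1-c=j$, so its real points form a cone in $R'$ of real dimension at most $j$.
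\end{proof}

\section{Existential closedness}\label{ec}

\subsection{The real equations}

\begin{lemma}\label{cd}
Let $\cF$ be a sheaf on $\R^d$ whose stalks vanish outside a countable union of real algebraic sets of dimension at most $e$. Then $H^i_c(\R^d,\cF)=0$ for $i>e$.
\end{lemma}

\begin{proof}
Compactly supported cohomology commutes with filtered colimits, so we may assume that $\cF$ is generated by finitely many local sections. Filtering, we may assume that it is generated by one. Then $\cF$ is the constant sheaf on the support $Z$ of that section, extended by zero, and $Z$ is locally closed. By the countable sum theorem of dimension theory, $Z$ has covering dimension at most $e$, and this bounds its cohomological dimension.
\end{proof}

\begin{theorem}\label{real}
Let $X$ and $\eta_1,\dots,\eta_r$ be as in section~\ref{setting}, and let
\[\rho=(h_{\eta_1},\dots,h_{\eta_r}):X\to\R^r.\]
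Then $\rho$ is surjective. Indeed, for every affine line $\ell\subseteq\R^r$, each connected component of $\rho^{-1}(\ell)$ maps onto $\ell$.
\end{theorem}

\begin{proof}
We may assume $r\ge1$. Let $Y$ be the preimage under $\rho$ of a closed ray. We first show that
\begin{equation}\label{ray}
H^i_c(Y,\Q)=0\quad\text{for } i>2n-r.
\end{equation}
After changing the basis of $R$, there are constants $c_j$ such that, with $f_j=h_{\eta_j}-c_j$, the set $Y$ is given by $f_1=\dots=f_{r-1}=0$ and $f_r\ge0$. Consider the closed set
\[I=\Big\{(x,\lambda)\in X\times\R^{r-1}\ \Big|\ f_r(x)+\sum_{j<r}\lambda_jf_j(x)\ge0\Big\}.\]

Project $I$ to $X$. Over $Y$ it is the product $Y\times\R^{r-1}$, and over any other point its fibre is empty or a closed half-space. Hence
\[H^{i+r-1}_c(I,\Q)\cong H^i_c(Y,\Q).\]

Now let $\pi$ be the projection of $I$ to $\R^{r-1}$. The stalk of $R^{2n-j}\pi_!\Q$ at $\lambda$ is zero unless $\eta_r+\sum_{l<r}\lambda_l\eta_l\in\Sigma_j$. A cone of dimension at most $j$ meets this affine hyperplane of $R$ in dimension at most $j-1$. So proposition~\ref{support} and lemma~\ref{cd} give
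\[H^l_c(\R^{r-1},R^{2n-j}\pi_!\Q)=0\quad\text{for } l\ge j.\]
The direct images of degree above $2n$ are zero. By the Leray spectral sequence, $I$ has no compactly supported cohomology in degree $2n$ or higher. This proves \eqref{ray}.

The map $\rho$ is a submersion, so $\rho^{-1}(\ell)$ is an oriented manifold of dimension $2n-r+1$. Let $Y_0$ be one of its components. If the interval $\rho(Y_0)$ is not all of $\ell$, it lies in a closed ray of $\ell$, and $Y_0$ is open and closed in the preimage $Y$ of that ray. But $H^{2n-r+1}_c(Y_0,\Q)=\Q$, contradicting \eqref{ray}. So $\rho(Y_0)=\ell$. Applying this to all the lines through one value of $\rho$ shows that $\rho$ is surjective.
\end{proof}

\subsection{Analytic subgroups}

\begin{lemma}\label{periods}
If $\eta\in LG^*$ vanishes on $\Lambda_G$, then it is the differential of an algebraic homomorphism $G\to\ga$.
\end{lemma}

\begin{proof}
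The form is the differential of a holomorphic homomorphism $\chi:G\to\C$, which must be trivial on the maximal torus. Dividing by this torus and by $U_G\cap\ker\chi$, we may assume that $G$ is an abelian variety, in which case $\chi=0$, or an extension of an abelian variety by a copy of $\ga$ on which $\chi$ is injective. In the latter case $\ker\chi$ maps isomorphically to the abelian variety. It is therefore compact, and so algebraic by Chow's theorem. Then $G=\ker\chi\times\ga$, and $\chi$ is algebraic.
\end{proof}

\begin{theorem}[Intersections with analytic subgroups]\label{analytic}
Let $G$ be a complex group and $\h$ a complex subspace of $LG$, such that no nonzero algebraic homomorphism $G\to\ga$ kills $\exp_G\h$. Let $V$ be an irreducible subvariety of $G$ with $T_vV+\h=LG$ at some smooth point $v$. Then for every $g\in G$, the set $V\cap(g+\exp_G\h+G_\tors)$ is Zariski-dense in $V$. The same is true with any dense subset of $K_G$ in place of $G_\tors$.
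\end{theorem}

\begin{proof}
Let $X$ be any nonempty Zariski-open subset of $V$ which is smooth and satisfies $T_vX+\h=LG$ everywhere. It is enough to find one point of the intersection in $X$.

Let $R$ be the real vector space of forms which vanish on $\h$ and have imaginary periods. Their real parts are exactly the real linear functionals which vanish on $\h+\R\Lambda_G$. So the common kernel of the homomorphisms $h_\eta$, for $\eta\in R$, is $\exp_G\h+K_G$.

A form in $R\cap iR$ vanishes on $\h$ and on $\Lambda_G$, so it is zero by lemma~\ref{periods} and the hypothesis on $\h$. Thus a real basis of $R$ is $\C$-linearly independent on $LG/\h$, and hence on each $T_vX$. By theorem~\ref{real} there is $v\in X$ with $\rho(v)=\rho(g)$. In other words, the set $X-g+\exp_G\h$ meets $K_G$. This set is open in $G$, being the image of a submersion $X\times\h\to G$, so it meets every dense subset of $K_G$.
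\end{proof}

\subsection{Differential forms}

We need Ax's theorem in a form which allows vector subgroups. For $\zeta\in LG^*$, let $\omega_\zeta$ be the invariant form $\zeta(y)-d\langle\zeta,x\rangle$ on $TG$, and let $W_G$ be the space of these forms. Over $\C$, their common kernel is the tangent space to the graph of $\exp_G$. If $C\subseteq F$ are fields over which $G$ is defined, each $p\in TG(F)$ gives K\"ahler differentials $\omega(p)\in\Omega(F/C)$. They depend additively on $p$, and they vanish for $p\in TG(C)+\Diag_G(F)$. We write $\langle p\rangle$ for their $F$-linear span, which has dimension at most $\dim G$.

\begin{lemma}\label{ax}
Let $F$ be an algebraically closed field of characteristic zero, and $\Delta$ a set of derivations of $F$ with common constant field $C$. Let $G$ be defined over $C$, and let $p=(x,y)\in TG(F)$ be such that $\Delta$ annihilates $\langle p\rangle$. Let $N$ be the smallest subgroup over $C$ which has a $C$-coset containing $y$, and put $H=N^t$. Then $p\in TG(C)+TN(F)$, and
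\[p=\gamma+p_0+\delta,\qquad \gamma\in TG(C),\quad p_0\in TH(F),\quad \delta\in\Diag_G(F).\]
In $\Omega(F/C)$, the space $\langle p\rangle=\langle p_0\rangle$ has dimension exactly $\dim H$.
\end{lemma}

\begin{proof}
If $\zeta$ vanishes on $LN$ then $\zeta(y)=0$, so $\langle\zeta,x\rangle$ is constant. Hence, after subtracting a constant point, $p\in TN(F)$. Write $N=H\times U$ with $U$ a vector group, and accordingly $p=p_0+(x_1,y_1)$. The forms in $W_U$ show that $y_1-x_1$ is constant. This gives the decomposition, and the second coordinate of $p_0$ lies in no $C$-coset of a proper subgroup of $H$.

Suppose $\dim\langle p_0\rangle<\dim H$. We argue as in \cite{Ax71} and \cite[\S3.3]{Kir09}. For a basis $(\omega_j)$ of $W_H$, take a relation $\sum\alpha_j\omega_j(p_0)=0$ with as few terms as possible and with some $\alpha_j=1$. The forms $\omega_j(p_0)$ are closed and annihilated by each $D\in\Delta$, so their Lie derivatives along $D$ vanish. Hence $\sum(D\alpha_j)\omega_j(p_0)=0$, and by minimality every $\alpha_j$ lies in $C$.

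So for some $\zeta\ne0$, the form $\omega_\zeta$ vanishes on the locus $Z$ of $p_0$ over $C$, and hence on the subgroup of $TH$ generated by $Z-Z$. This subgroup maps onto $H$, so its torsion maps onto $H_\tors$. The torsion of $TH$ is $0\times H_\tors$, so the subgroup contains $0\times H$. Then $\zeta=0$, a contradiction.
\end{proof}

\subsection{Rotund subvarieties}

\begin{theorem}[Existential closedness modulo torsion]\label{EC}
Let $G$ be a complex group with dense torsion, and let $V$ be an irreducible subvariety of $TG$. Suppose that $V$ is rotund, or just that a basis of $W_G$ is linearly independent on the tangent space at some smooth point of $V$. Then $V\cap\Gamma_G$ is Zariski-dense in $V$. For every sufficiently large integer $m$, the image of $V$ under multiplication by $m$ meets the graph of $\exp_G$.
\end{theorem}

\begin{proof}
First we show that rotundity implies the independence condition. Let $F=\C(V)^\alg$ and let $p\in V(F)$ be the generic point. Let $\Delta$ consist of the derivations of $F$ over $\C$ which annihilate $\langle p\rangle\subseteq\Omega(F/\C)$, let $C$ be their constant field, and take $H$ from lemma~\ref{ax}. The space $\langle p\rangle$ is the annihilator of $\Delta$, so it contains $dC$, and its image in $\Omega(F/C)$ has dimension $\dim H$. The image of $p$ in $T(G/H)/\Diag_{G/H}$ is a $C$-point, so rotundity gives $\td(C/\C)\ge\dim G/H$. Therefore
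\[\dim\langle p\rangle=\td(C/\C)+\dim H\ge\dim G,\]
as required.

Now apply theorem~\ref{analytic} to the group $TG$, with $\h$ the Lie algebra of the graph of $\exp_G$. A homomorphism $TG\to\ga$ is trivial on $0\times G$, because $G$ has dense torsion, so it is zero if it kills the graph. This gives the Zariski density.

Let $X$ be the set of smooth points of $V$ where the forms are independent. The set
\begin{equation}\label{errors}
O=\{y-\exp_Gx\mid (x,y)\in X\}
\end{equation}
is open in $G$, and we have just seen that it meets $K_G$. A nonempty open subset of a compact real torus is mapped onto the torus by multiplication by any large $m$. So $0\in mO$, which is the last assertion.
\end{proof}

\begin{cor}
Let $G$ and $V$ be as in theorem~\ref{EC}. Suppose that $V$ is stable under translation by a linear subspace $L\subseteq LG$, and that the closure of $\exp_GL$ in the complex topology contains $K_G$. Then $V$ meets the graph of $\exp_G$.
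\end{cor}

\begin{proof}
The open set \eqref{errors} is stable under $\exp_GL$, and hence under its closure. It meets $K_G$, so it contains $0$.
\end{proof}

\section{Quasiminimality}\label{qm}

\subsection{The pregeometry}

The following properties come directly from the definition of $\Gamma_G$ and the facts in section~\ref{groups}.
\begin{itemize}
\item[G1] $\Gamma_G$ is a subgroup of $TG$ containing $\Diag_G$, and it equals $\Diag_G$ if $G$ is a vector group.
\item[G2] $\Gamma_{G\times G'}=\Gamma_G\times\Gamma_{G'}$, and $\Gamma_H=\Gamma_G\cap TH$ for each subgroup $H$ of $G$.
\item[G3] If $f:G\to G'$ is a homomorphism then $Tf(\Gamma_G)\subseteq\Gamma_{G'}$, with equality if $f$ is surjective. If $f$ is an isogeny then $\Gamma_G=(Tf)^{-1}(\Gamma_{G'})$.
\end{itemize}

Let $k$ be a countable algebraically closed subfield of $\C$. Let $\Xi\subseteq\Omega(\C/k)$ be the sum of the spaces $\langle p\rangle$, for all groups $G$ defined over $k$ and all $p\in\Gamma_G$. For $A\subseteq\C$, let $\cl_k(A)$ be the set of $b\in\C$ such that $db$ lies in the span of $\Xi$ and $dA$. It is an algebraically closed field containing $k$ and $A$.

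\begin{lemma}\label{ccp}
If $A$ is countable then so is $\cl_k(A)$.
\end{lemma}

\begin{proof}
We may take $A$ to be an algebraically closed field containing $k$. Let $b\in\cl_k(A)$. Using products, there are a single group $G$ over $k$ and a point $p\in\Gamma_G$ with $db\in\langle p\rangle$ in $\Omega(A(b,p)/A)$. The locus of $(b,p)$ over $A$ has a smooth open subset $Y$, defined over $A$, on which the forms in $W_G$ have constant rank and span the differential of the first coordinate.

Locally on $Y$, the condition of lying over $\Gamma_G$ defines countably many fibres of the map $\log y-x$, which has constant rank. The first coordinate is locally constant on each fibre. So it takes only countably many values at the points of $Y$ over $\Gamma_G$, and $b$ is one of them. There are only countably many choices of $G$ and $Y$.
\end{proof}

Starting from any countable algebraically closed $k_0$, put $k_{i+1}=\cl_{k_i}(\emptyset)$. The union $k$ of these fields is countable, and satisfies $\cl_k(\emptyset)=k$ by finite character. We fix such a $k$ and drop the subscript. From now on, groups and homomorphisms are defined over $k$.

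The derivations of $\C$ over $k$ which annihilate $\Xi$ have constant field $k$, so lemma~\ref{ax} applies to every $p\in\Gamma_G$ with $C=k$. Also, if $x\in LG(k)$ and $y=\exp_Gx$, then $\zeta(y)\in\Xi$ for every invariant form $\zeta$, and so $y\in G(k)$. It follows that a surjective homomorphism $G\to G'$ maps $\Gamma_G(k)$ onto $\Gamma_{G'}(k)$.

\subsection{Bases}

Say that $p=(x,y)\in\Gamma_G$ is \emph{free} if $\langle p\rangle\subseteq\Omega(\C/k)$ has dimension $\dim G$. By lemma~\ref{ax}, this holds exactly when $G$ has dense torsion and $y$ lies in no $k$-coset of a proper subgroup.

The letters $A$ and $B$ will denote algebraically closed subfields of $\C$ of finite transcendence degree over $k$. For $p,q\in TG(A)$, write $p\equiv q$ if $p-q\in\Gamma_G(k)+\Diag_G(A)$. This relation preserves membership of $\Gamma_G$ and the space $\langle p\rangle$, and hence freeness.

\begin{lemma}\label{free part}
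For each $p\in\Gamma_G(A)$ there are a subgroup $H$ of $G$ and a free point $p_0\in\Gamma_H(A)$ with $p\equiv p_0$. If $f:G\to G'$ is a homomorphism and $Tf(p)$ is free, then $f(H)=G'$.
\end{lemma}

\begin{proof}
Take $N=H\times U$ as in lemma~\ref{ax}. The image of $p$ in $T(G/N)$ lies in $\Gamma_{G/N}(k)$. Subtracting a lift from $\Gamma_G(k)$ leaves a point of $\Gamma_N=\Gamma_H\times\Diag_U$. Its first component $p_0$ is free, because $\langle p_0\rangle=\langle p\rangle$ has dimension $\dim H$. If $Tf(p)$ is free then $f(N)=G'$, so $f(H)=(G')^t=G'$.
\end{proof}

Let $d(A)$ be the dimension of the span of $dA$ in $\Omega(\C/k)/\Xi$. If $a\in\Gamma_G(A)$ is free then $\langle a\rangle$ lies both in $\Xi$ and in the span of $dA$, so
\begin{equation}\label{predim}
d(A)\le\td(A/k)-\dim G.
\end{equation}

\begin{defn}
A free point $a\in\Gamma_G(A)$ is a \emph{basis} of $A$ if equality holds in \eqref{predim}. Let $\cI$ be the set of field isomorphisms $\sigma:A\to A'$ over $k$ such that $A$ has a basis $a$ for which $\sigma a$ is a basis of $A'$.
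\end{defn}

The fields which have a basis play the part of the self-sufficient substructures of \cite{Kir09}. The identity map of $k$ lies in $\cI$, and $\cI$ is closed under inverses. If $\sigma:A\to A'$ is in $\cI$ then $d(A)=d(A')$.

\begin{lemma}\label{partial iso}
Each $\sigma\in\cI$ preserves all the relations $\Gamma_G$.
\end{lemma}

\begin{proof}
Let $a\in\Gamma_G(A)$ and $\sigma a$ be bases, and let $q\in\Gamma_{G'}(A)$. Lemma~\ref{free part} gives a subgroup $H$ of $G\times G'$ and a free point $p_0\in\Gamma_H(A)$ with $(a,q)\equiv p_0$. The projection $H\to G$ is surjective, and $\dim H\le\dim G$ by \eqref{predim}, so it is an isogeny. It sends $\sigma p_0$ to a point equivalent to $\sigma a$, so $\sigma p_0\in\Gamma_H$ by G3. Projecting to $G'$ gives $\sigma q\in\Gamma_{G'}$. The same argument applies to $\sigma^{-1}$.
\end{proof}

\begin{lemma}\label{hull}
Let $a\in\Gamma_G$ be a basis of $A$, and let $b\in\cl(A)$. Then there are a field $B\supseteq A(b)$ with $d(B)=d(A)$, a basis $p\in\Gamma_{G_1}$ of $B$, and a surjective homomorphism $\pi:G_1\to G$ with $T\pi(p)=a$.
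\end{lemma}

\begin{proof}
Choose $q\in\Gamma_{G'}$ such that $db\in\langle q\rangle$ in $\Omega(F/A)$, where $F=A(b,q)^\alg$. Let $\Delta$ consist of the derivations of $F$ over $A$ which annihilate $\langle q\rangle$, and let $B$ be their constant field. Then $b\in B$, and $dB\subseteq\langle q\rangle$ in $\Omega(F/A)$.

Apply lemma~\ref{ax} with constant field $B$, to write $q=\gamma+q_0+\delta$ with $q_0\in TH(F)$. The group $H$ has dense torsion, so it is defined over $k$. The image $\bar q$ of $q-\delta$ in $T(G'/H)$ is then a $B$-point of $\Gamma_{G'/H}$. Modulo $\langle\bar q\rangle$, the space $\langle q\rangle$ is spanned by $\dim H$ forms, and these remain independent in $\Omega(F/B)$. Hence the forms $\omega(\bar q)$ span $\Omega(B/A)$.

Now apply lemma~\ref{free part} to $(a,\bar q)$. We get a free point $p\in\Gamma_{G_1}(B)$ whose forms span $\Omega(B/A)$, and a surjection $\pi:G_1\to G$ with $T\pi(p)\equiv a$. The difference lifts to $\Gamma_{G_1}(k)+\Diag_{G_1}(B)$, so we may arrange that $T\pi(p)=a$. The forms pulled back from $W_G$ then vanish in $\Omega(B/A)$, so $\td(B/A)\le\dim G_1-\dim G$. Thus
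\[\td(B/k)-\dim G_1\le\td(A/k)-\dim G=d(A)\le d(B),\]
and by \eqref{predim} there is equality throughout.
\end{proof}

\subsection{The back-and-forth argument}

\begin{prop}\label{extend}
For every $\sigma:A\to A'$ in $\cI$ and every $b\in\C$, there is an extension of $\sigma$ in $\cI$ whose domain contains $b$. If $b\notin\cl(A)$, it can be chosen to send $b$ to any given $b'\notin\cl(A')$.
\end{prop}

\begin{proof}
Let $a\in\Gamma_G$ and $\sigma a$ be bases. Suppose $b\notin\cl(A)$. By lemma~\ref{ccp} there is some $b'\notin\cl(A')$. Adjoining $b$ to $A$ increases both $d$ and the transcendence degree by one, so $a$ is a basis of $A(b)^\alg$. Likewise $\sigma a$ is a basis of $A'(b')^\alg$, and any extension of $\sigma$ to these fields which sends $b$ to $b'$ lies in $\cI$.

Now suppose $b\in\cl(A)$, and take $B$, $p$ and $\pi$ from lemma~\ref{hull}. We use the following observation, which applies to $A'$ as well as to $A$.
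\begin{itemize}
\item[$(*)$] Let $Z\subseteq TG'$ be an irreducible variety over $A$ of dimension $\dim G'-\dim G$. Then any free point $q\in Z\cap\Gamma_{G'}$ is generic in $Z$ over $A$, and is a basis of $A(q)^\alg$.
\end{itemize}
Indeed $\td(A(q)/k)-\dim G'\le d(A)\le d(A(q)^\alg)$, and \eqref{predim} forces equality.

\Step{1: The vector part of the kernel}
Write the identity component of $\ker\pi$ as $N\times U$, where $N$ has dense torsion and $U$ is a vector group. Let $G_2=G_1/N$, and let $\bar p=(\bar x,\bar y)$ be the image of $p$ in $TG_2$, which is free. By adding a $B$-point of $\Diag_U$ to $p$, we may assume that $\bar x$ is an $A$-point. Write $a=(x_a,y_a)$. Then $\bar p$ lies in $Z=\{\bar x\}\times Z_0$, where $Z_0$ is a component of the fibre of $G_2\to G$ over $y_a$. The variety $Z$ is defined over $A$ and has dimension $\dim G_2-\dim G$.

Since $\sigma a\in\Gamma_G$, we can add a torsion point to $\exp_{G_2}(\sigma\bar x)$ to obtain a point $\bar y'$ of $\sigma Z_0$. So $\bar p'=(\sigma\bar x,\bar y')$ lies in $\sigma Z\cap\Gamma_{G_2}$. If $\bar y'$ lies in a $k$-coset of a subgroup $H$, then $H$ maps onto $G$, because $\sigma a$ is free. Hence $G_2/H$ is a vector group, and so it is trivial. Thus $\bar p'$ is free.

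By $(*)$, the map $\sigma$ extends to an element of $\cI$ which sends $\bar p$ to $\bar p'$. Replacing $A$, $a$ and $G$ by $A(\bar p)^\alg$, $\bar p$ and $G_2$, we may assume that $\ker\pi=N$. We still have $d(B)=d(A)$.

\Step{2: Solutions on the other side}
Choose $t_1,\dots,t_e\in A$, with $e=d(A)$, whose differentials are independent modulo $\Xi$. Together with a basis of $\langle a\rangle$, the $dt_i$ form a basis of $\Omega(A/k)$. Together with a basis of $\langle p\rangle$, they form a basis of $\Omega(B/k)$. In particular the forms $\omega(p)$ span $\Omega(B/A)$. So $B=A(p)^\alg$, and the locus $V$ of $p$ over $A$ has dimension $\dim N$.

Let $V^\circ$ be a nonempty smooth affine open subset of $V$, defined over $A$, on which the forms in $W_{G_1}$ span the cotangent bundle. By G3 there is $g\in\Gamma_{G_1}$ with $T\pi(g)=\sigma a$. Then $\sigma V^\circ-g$ is a subvariety of $TN$ of dimension $\dim N$, and a basis of $W_N$ is linearly independent on its tangent spaces. By theorem~\ref{EC} there is a point
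\[p'=(x',y')\in\sigma V^\circ\cap\Gamma_{G_1}.\]
By $(*)$, it only remains to choose $V^\circ$ so that any such $p'$ is free. For then $\sigma$ extends to an element of $\cI$ with domain $B$ which sends $p$ to $p'$.

\Step{3: A Wronskian}
Let $\cO\subseteq A(p)$ be the coordinate ring of $V^\circ$. The module $\Omega(\cO/k)$ is free on the $dt_i$ and the forms $\omega_j(p)$, where $(\omega_j)$ is a basis of $W_{G_1}$. Let $D_1,\dots,D_e$ be the derivations of $\cO$ over $k$ which are dual to the $dt_i$ and annihilate $\langle p\rangle$. An element of $A(p)$ killed by all the $D_i$ has its differential in $\Xi$, so their constant field is $k$.

Since $\sigma a$ is a basis of $A'$, the differentials $d(\sigma t_i)$ are independent modulo $\Xi$. Choose derivations $D'_i$ of $\C$ over $k$ which annihilate $\Xi$ and are dual to them. Let $\tau:\cO\to\C$ be the homomorphism which extends $\sigma$ and sends $p$ to $p'$. Then $D_i'\circ\tau=\tau\circ D_i$, since the two sides agree on our basis of $\Omega(\cO/k)$.

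Write $p=(x,y)$. For each invariant form $\zeta$ on $G_1$ over $k$, let $v_\zeta\in\cO^e$ be the tuple of values of $\zeta(y)$ on $D_1,\dots,D_e$. Choose a $k$-basis $v_1,\dots,v_m$ of the space of these tuples. Consider the matrix with $m$ columns and infinitely many rows whose $j$th column lists the entries of $v_j$ and all their iterated derivatives. Its kernel in $A(p)^m$ is stable under the $D_i$, so it has a basis with entries in $k$, and is therefore zero. So some $m\times m$ minor is nonzero. Shrink $V^\circ$ to make this minor invertible in $\cO$. As $\tau$ commutes with the derivations, the tuples $\tau(v_j)$ are then linearly independent over $k$. That is, $\tau(v_\zeta)=0$ implies $v_\zeta=0$.

Suppose now that $y'$ lies in a $k$-coset of a subgroup $H$ of $G_1$. For each $\zeta$ vanishing on $LH$ we have $\zeta(y')=0$, so $\tau(v_\zeta)=0$, and so $v_\zeta=0$. Hence the image of $y$ in $G_1/H$ is constant for the $D_i$, and is a $k$-point. Since $p$ is free, $H=G_1$. Thus $p'$ is free.
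\end{proof}

\begin{theorem}[Quasiminimality]\label{QM}
In the expansion of the complex field by the relations $\Gamma_G$, for all complex groups $G$, every subset of $\C$ which is definable with parameters is countable or has countable complement.
\end{theorem}

\begin{proof}
A formula mentions only finitely many groups and parameters. Choose $k$ as above so that they are all defined over $k$. By lemma~\ref{partial iso} and proposition~\ref{extend}, $\cI$ is a back-and-forth system for the language of the groups over $k$, so its members are elementary maps. Applying the proposition to the identity map of $k$, we see that any two elements of $\C\smallsetminus k$ have the same type over $k$. So the set defined by the formula, or its complement, is contained in the countable field $k$.
\end{proof}

We close with two remarks on the scope of the theorems.

\begin{prop}
The expansion of the complex field by the groups $\exp_G\h+G_\tors$, for all complex groups $G$ and all complex subspaces $\h\subseteq LG$, is quasiminimal. In particular it does not define $\R$.
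\end{prop}

\begin{proof}
Each of these groups is the projection to $G$ of $\Gamma_G\cap(\h\times G)$, so it is definable in the structure of theorem~\ref{QM}.
\end{proof}

\begin{prop}
The condition on homomorphisms to $\ga$ cannot be omitted from theorem~\ref{analytic}. In theorem~\ref{EC}, the group $\Gamma_G$ cannot be replaced by the graph of $\exp_G$ without a further hypothesis on $V$.
\end{prop}

\begin{proof}
In $\ga^2$, the hyperbola $z_1z_2=1$ is everywhere transverse to the direction of a coordinate axis, but does not meet that axis. In $T\gm^2$, the surface given by $x_1=0$ and $y_2=y_1-1$ is rotund, but a point of it on the graph of the exponential map would have $y_2=0$.
\end{proof}

\end{document}
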